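# Detecting separation with fewer than √n regressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether maximum likelihood estimates exist for a generalized linear model is a question about $n$ linear inequalities. In models with many fixed effects, it is natural to answer it using weighted least-squares regressions alone. Since 1988, the best worst-case bound on the number of regressions, as a function of $n$, has been of order $\sqrt n$ per bit of accuracy. This paper proves that the exponent $1/2$ is not optimal. A randomized algorithm finds every separated observation, for any design, with $O(n^{0.49999}\log 2\kappa)$ regressions in expectation, where $\kappa$ is a condition number. The same algorithm halves the duality gap of any linear program, from a centered point, with $O(n^{0.49999})$ linear system solves. The result bounds the number of regressions and makes no claim about running time.

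## 1 Introduction

Maximum likelihood estimates for logit, probit and Poisson models fail to exist when a linear combination of the regressors perfectly predicts some outcomes (Albert and Anderson, 1984; Verbeek, 1989). Correia, Guimarães and Zylkin (2019), henceforth CGZ, show that the remaining parameters can be estimated once these separated observations are withheld. Finding them is a linear program. With high-dimensional fixed effects, general linear programming solvers become impractical while weighted regressions stay cheap. CGZ therefore propose an "iterative rectifier" that uses the design only through regressions. They do not bound how many it needs.

This paper asks how few regressions suffice. Any system of linear inequalities can arise from a design, so this is also the question of how many weighted linear systems one must solve to solve a linear program.

The classical answer is Renegar's (1988): $O(\sqrt n)$ per halving of the error. Lee and Sidford (2019) replace $n$ by the rank, up to logarithms. That leaves the bound at $\sqrt n$ when rank and corank are both proportional to $n$, as for binary outcomes in short panels. Smaller exponents are known for special structures, such as unit-capacity flows (Mądry, 2013; Kathuria, Liu and Sidford, 2020) and M-matrices (Vladu, 2025). Rescaling methods find all separated observations but do not beat the square root (Dadush, Végh and Zambelli, 2016; Peña and Soheili, 2020).

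Recent advances concern other resources. Jiang, Kyng and Zöcklein (2026) need only logarithmically many iterations, but each computes an entire projection matrix. The new strongly polynomial algorithms (see Li, Tang and Fang, 2026) also work with the explicit matrix. To my knowledge, no bound of the form $n^{1/2-c}$ was known for general designs, even allowing unlimited computation between regressions.

I make three contributions. First, I prove such a bound for linear programming. Second, I deduce the same bound for finding all separated observations. Third, I give a six-observation example in which the iterative rectifier misses one. The improvement in the exponent is tiny, and the work between regressions is heavy: it consists of convex programs and monotone variational inequalities of polynomial size, which I assume are solved exactly.

Several ingredients are borrowed. Learning a matrix inside an extragradient method (Nemirovski, 2004) to save queries is the idea of Karmarkar, O'Carroll and Sidford (2025, 2026) for matrix games. The $\ell_1$ bound on a long step is classical and is central to Jiang, Kyng and Zöcklein. Projection onto accumulated cuts follows Lemaréchal, Nemirovskii and Nesterov (1995), and one step uses the regret argument of Zinkevich (2003). Random sketches have been used to make interior-point iterations cheaper (van den Brand et al., 2020). Here they reduce the number of solves.

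Section 2 states the results. Section 3 presents and analyzes the algorithm. Section 4 gives the example, and Section 5 concludes. Two lemmas are proved in the Appendix.

## 2 Separation and weighted regressions

Let $X$ be a design of full column rank $M$, with rows $X_i$ and outcomes $y_i\in[0,\bar y]$. Suppose $n$ observations have $y_i\in\{0,\bar y\}$, and call the others interior. Reverse the sign of each row with $y_i=0$, and define
$$L=\{(X_i\gamma)_{i\text{ not interior}}:\ X_i\gamma=0\text{ for all interior }i\}\subseteq\mathbb R^n .$$
Observation $i$ is *separated* if $u_i>0$ for some nonnegative $u\in L$. For logit, probit and Poisson models, estimates exist exactly when no observation is separated (CGZ, Proposition 1).

A *regression* takes positive weights $\omega$ and one regressand $u\in\mathbb R^n$, and returns
$$\arg\min_{\hat u\in L}\sum_i\omega_i(u_i-\hat u_i)^2 .$$
This is least squares with equality constraints, which CGZ implement by giving interior observations large weights. The algorithms below have no other access to $L$, which may be any real subspace.

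By Tucker's (1956) theorem, each $i$ lies in the support of a nonnegative vector from exactly one of $L$ and $L^\perp$. Put
$$\kappa=\max_i\ \min\{\|u\|_1/u_i:\ u\in L\cup L^\perp,\ u\ge0,\ u_i>0\}.$$
If $X$ has integer entries bounded in absolute value by $\bar x$, Cramer's rule gives $\kappa\le nM!\,\bar x^M$.

**Proposition 1** (Detecting separation). *Given $\bar\kappa\ge\kappa$, a randomized algorithm returns exactly the set of separated observations, using $O(n^{0.49999}\log2\bar\kappa)$ regressions in expectation.*

This follows from a general result. Products, quotients and roots of vectors are taken coordinatewise. Call a pair $x,s\in\mathbb R^n$ of positive vectors *$\mu$-centered* if $\|xs/\mu-\mathbf 1\|\le1/10$.

**Proposition 2** (Following the central path). *Given a $\mu^\circ$-centered pair $(x^\circ,s^\circ)$ and $\mu\in[\mu^\circ/2,2\mu^\circ]$, a randomized algorithm returns a $\mu$-centered pair with $x-x^\circ\in L$ and $s-s^\circ\in L^\perp$, using $O(n^{0.49999})$ regressions in expectation. The implied constant is absolute.*

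For a linear program in standard form with constraint matrix $\mathsf A$, take $L=\ker\mathsf A$. A regression is then one linear system in $\mathsf A\,\mathrm{diag}(1/\omega)\,\mathsf A^\top$, and $x^\top s$ is the duality gap. From a centered feasible pair, $O(n^{0.49999}\log(2/\varepsilon))$ solves in expectation therefore multiply the gap by at most $\varepsilon$.

To prove Proposition 1, start from $x=s=\mathbf 1$ and double $\mu$ until $0.9\mu>\bar\kappa^2$. Every $u\in L$ satisfies $u^\top s=u^\top\mathbf 1$. If $i$ is separated, this gives $s_i\le\bar\kappa$, and hence $x_i>\bar\kappa$. Otherwise, the same argument with $u\in L^\perp$ gives $x_i\le\bar\kappa$. The separated observations are thus those with $x_i>\bar\kappa$. ∎

## 3 Following the path with fewer regressions

The point we seek has $\ell_1$ norm $O(n)$, so only about $\sqrt n$ of its coordinates can exceed $\sqrt n$. The difficulty is to avoid spending one regression on each. The algorithm runs a batch of random regressions at the outset and reuses them to predict the effect of coordinates that become large later. Prediction can fail for coordinates that interact strongly with those already large. These are few, and they are handled in batches at a cost proportional to the square root of their number.

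### 3.1 Preliminaries

Write $z=(x,s)\in\mathbb R^{2n}$. The indices of $x_i$ and $s_i$ are *partners*, and $\bar S$ is the set of partners of an index set $S$. Let $P_S\delta=\delta_S$ be the restriction of $\delta$ to $S$. Let $J$ exchange the two halves of a vector, let $\mathcal L=L\times L^\perp$, and let $A$ be the orthogonal projection onto $\mathcal L^\perp$. Throughout, $C$ denotes an absolute constant that may change from line to line.

Call $z$ *feasible* if $z-z^\circ\in\mathcal L$. Since $\langle u,Ju'\rangle=0$ on $\mathcal L$, any two feasible points satisfy
$$\langle z,Jz'\rangle=x^\top s+x'^\top s'. \tag{1}$$

Rescaling coordinates only changes regression weights and regressands. We may therefore assume $\mu=1$ and $x^\circ=s^\circ$. Let $z^*$ be the central point, that is, the positive feasible point with $x^*s^*=\mathbf 1$ (Wright, 1997, Chapter 2). By (1), $\|z^*\|_1\le5n$, so
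$$z^*\in\mathcal B:=[1/(5n),\,5n]^{2n}.$$
Measure distance to $z^*$ by the convex function
$$\mathcal D(p)=\sum_i\frac{(p_i-z_i^*)^2}{p_iz_i^*}.$$

**Lemma 1.**

*(a) From any $p>0$, a feasible $1$-centered pair can be found with $O(1+\sqrt{\mathcal D(p)})$ regressions.*

*(b) Given $k$ pairs of partners and $W\ge1$ with $kW^2\le n$, one can use $O(1+W\sqrt k)$ regressions to select an index from each pair so that the selected entries of $z^*$ sum to at most $Cn/W$.*

The proof, in the Appendix, uses only Newton steps. Since $\mathcal D(\mathbf 1)\le10n$, part (a) recovers the classical bound, so we may assume $n$ is large. Set
$$\lambda=\lceil n^{0.00001}\rceil,\qquad \ell=\lambda^{16},\qquad \Lambda=\lambda^{24}=\ell^{3/2},\qquad B=\Lambda^{54},\qquad K=\Big\lceil\frac{\sqrt n}{\lambda\ell B}\Big\rceil,$$
$$\Delta=\frac{\lambda n}{BK},\qquad \sigma=\frac{\Delta}{\Lambda^{14}},\qquad \rho^2=\frac{\lambda\Delta^2}{\Lambda},\qquad m=K\Lambda^{15}.$$
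Every fixed power of $\log n$ is $o(\lambda)$. Also $\sqrt n\ge\Lambda^{2000}$ and $\frac12\lambda^2\ell\sqrt n\le\Delta\le\lambda^2\ell\sqrt n$.

By Lemma 1(a), it suffices to find $p$ with $\mathcal D(p)\le n/\lambda^2$ using $O(\sqrt n/\lambda)$ regressions.

### 3.2 Predicting regressions from a sketch

A *labeling* is a pair of disjoint index sets $(D,H)$ whose union has at most $\sqrt n\Lambda^{290}$ elements and contains no two partners. Indices in $\bar D\cup\bar H$ are *dead*. Indices outside $D\cup H\cup\bar D\cup\bar H$ form the set $U$. Informally, $D$ holds coordinates that are already large and $H$ holds those that interact with them.

Define weights $d_i=1$ on $U$, $d_i=\Lambda^{-1}$ on $H$ and $d_i=\Lambda^{-59}$ on $D$, with reciprocal weights on partners. Let $\|\delta\|_d^2=\sum_i d_i\delta_i^2$, and let $A_d\delta$ be the residual from projecting $\delta$ onto $\mathcal L$ in this norm. Applying $A$ or $A_d$ takes two regressions. Put
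$$G=J(I-2A_d),\qquad F(z)=Jz^\circ+G(z-z^\circ)-1/z .$$

Because partner weights are reciprocal, $\langle e,Je\rangle=0$ on the range of $A_d$. Hence $G$ is skew-symmetric. It equals $J$ on $\mathcal L$ and satisfies $|\langle\delta',G\delta\rangle|\le\|\delta'\|_d\|\delta\|_d$. In particular, $F(z^*)=0$, and for every labeling
$$\langle F(z),z-z^*\rangle=\mathcal D(z). \tag{2}$$

We now build a known approximation to $G$. Let $T=K\Lambda^{50}$. For each $k\in\{0,\dots,\Lambda^4-1,*\}$, draw a $2n\times T$ matrix $\Gamma_k$ with independent $N(0,1/T)$ entries and compute $A\Gamma_k$. This is the *sketch*. It is drawn once and serves for all labelings.

Given a labeling, define the matrices
$$a_0=P_U,\qquad a_{k+1}=a_k-\Lambda^{-2}P_HA_ka_k,\qquad a_*=\Lambda^{-4}\sum_{k<\Lambda^4}a_k .$$
Here $A_k$ is an estimate of $A$, obtained as follows for every $k$, including $*$. Let $R=[I,\ a_k]$ and $Y=(A\Gamma_k)^\top R$. Take the minimum-norm solution $(A_k,Z,\Xi)$ of the convex constraints
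$$\begin{gathered}0\preceq A_k\preceq I,\qquad\|Z\|_F\le\Lambda^{150},\qquad\|\Xi\|_F\le\Lambda^{300},\\ \|R^\top A_kR-Y^\top Y+Z^\top Y+Y^\top Z-\Xi\|_{\max}\le\lambda\Lambda^4/\sqrt T.\end{gathered} \tag{3}$$
If there is none, set $A_k=0$. Each step increases $\|a_k-P_U\|$ by at most $\Lambda^{-2}$, so $\|a_k\|\le2\Lambda^2$.

Write $b=\delta_{U\cup H}$ and $b'=\delta'_{U\cup H}$. Define two Euclidean norms and a skew-symmetric matrix $\tilde G$ by
$$|\delta|^2=\Lambda^{-59}\|\delta_D\|^2+\Lambda^{-1}\|b\|^2+\Lambda^{59}\|\delta_{\bar D\cup\bar H}\|^2,$$
$$\|\delta\|_Q^2=\langle\delta,Q\delta\rangle=|\delta|^2+\Lambda^{-1}\|a_*\delta\|^2+\Lambda\langle a_*\delta,A_*a_*\delta\rangle,$$
$$\langle\delta',\tilde G\delta\rangle=\langle Jb',(I-A_*)a_*\delta\rangle-\langle Jb,(I-A_*)a_*\delta'\rangle .$$
None of these requires a further regression. Since $\|\delta\|_d^2\le\Lambda|\delta|^2$ and $a_*\delta=a_*b$, we always have
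$$|\delta|\le\|\delta\|_Q\le3\Lambda^3|\delta|,\qquad|\langle\delta',(G-\tilde G)\delta\rangle|\le5\Lambda^3\|\delta'\|_Q\|\delta\|_Q. \tag{4}$$

The *score* of $i\in U$ is the sum, over $k<\Lambda^4$, of the squared norm of column $i$ of $P_{D\cup\bar D}Aa_k$. The next lemma improves (4) on sparse vectors that avoid high scores.

**Lemma 2.** *With probability $1-o(1)$ over the sketch, the following holds for all labelings simultaneously. Let $S\subseteq U\cup H$ have at most $m$ elements, and let all scores in $S\cap U$ be at most $2\Lambda^{-81}$. Then $\mathbb R^{D\cup S}$ has a subspace $\mathcal V$ of codimension at most $C\lambda^2K/\Lambda^4$ such that, for $\delta,\delta'\in\mathcal V$,*
$$\|\delta\|_Q^2\le C\big(|\delta|^2+\Lambda\|A\delta\|^2\big), \tag{5}$$
$$|\langle\delta',(G-\tilde G)\delta\rangle|\le C\|\delta'\|_Q\|\delta\|_Q. \tag{6}$$

The proof is in the Appendix. Uniformity matters because the algorithm's labelings depend on the sketch.

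### 3.3 The algorithm

Draw the sketch. Maintain a shrinking polytope $\mathcal K$, initially $\mathcal B$, and nondecreasing weights $c_i$, initially $1$. Define
$$\psi(z)=\sum_ic_i(z_i\log z_i-z_i+1),\qquad\mathcal H(z,p)=\sum_ic_i(\sqrt{z_i}-\sqrt{p_i})^2 .$$
The algorithm repeatedly minimizes $\psi$ over $\mathcal K$. Denote the minimizers by $z_0=\mathbf 1,z_1,\dots$ and the minimum values by $\Phi_0=0,\Phi_1,\dots$. It **stops** as soon as a minimization finds that $\mathcal K\cap\{\psi\le n\log^2n\}$ is empty.

A *block* repeats the following $\ell$ times: compute the next minimizer $z_t$, compute $e_t=A(z_t-z^\circ)$, and add the equation $\langle e_t,z-z^\circ\rangle=0$ to $\mathcal K$. Its output is a convex combination $p$ of its $\ell$ minimizers that minimizes $\|A(p-z^\circ)\|$.

There are at most $B$ *stages*, followed by one last minimization. Each stage has two parts.

**1. Choose a labeling.** Apply Lemma 1(b), with $W=\Lambda^{372}$, to all pairs in which the latest minimizer has an entry above $\sigma/4$. Declare the selected indices dead, let $D$ consist of their partners, and set $H=\emptyset$. Then perform $\Lambda^{186}$ rounds:

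- Estimate all scores of the current labeling within a factor of two.
- Call the set of indices in $U$ with estimate at least $\Lambda^{-81}$ the *frontier* of this labeling.
- Apply Lemma 1(b), with the same $W$, to the pairs meeting the frontier. Declare the selected indices dead and add their partners to $H$.

Pick one round uniformly at random and adopt the labeling with which it began. Its dead indices and its frontier are *frozen* for this stage. Add $\Lambda^{132}$ to $c_i$ for every frozen $i$.

**2. Add cuts.** Set $\mathcal W=\{0\}$. This subspace will record directions on which $G$ is known. Run a block to obtain $p_0$, and then run $K$ *windows*.

In window $w$, put $p=p_{w-1}$. Let $\Pi$ be the $Q$-orthogonal projection with kernel $\mathcal W$, write $\|\delta\|_\Pi=\|\Pi\delta\|_Q$, and set
$$\mathcal X=\{z\in\mathcal B:\ \mathcal H(z,p)\le\Delta,\ \|z-p\|_\Pi\le\rho\},\qquad G_1=\Pi^\top(G-\tilde G)\Pi .$$
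The matrix $G-G_1$ is known, because $G$ is skew-symmetric and known on $\mathcal W$.

Starting from $u_0=p$, do the following for $j=1,\dots,\ell$. Evaluate $F(u_{j-1})$ and find $v_j\in\mathcal X$ such that
$$\langle F(v_j)+(\lambda\Pi^\top Q\Pi-G_1)(v_j-u_{j-1}),\ z-v_j\rangle\ge0\qquad\text{for all }z\in\mathcal X. \tag{7}$$
The operator in (7) is a known, continuous, monotone function of $v_j$. A solution exists because $\mathcal X$ is nonempty, compact and convex. Evaluate $F(v_j)$ and choose
$$u_j\in\arg\min_{z\in\mathcal X}\ \langle F(v_j),z\rangle+\tfrac\lambda2\|z-u_{j-1}\|_\Pi^2 .$$
Add to $\mathcal K$ the *cut*
$$\langle F(v_j),v_j-z\rangle\ge n/\lambda^2. \tag{8}$$
After these $\ell$ steps, run a block to obtain $p_w$.

For $z\in\mathcal B$ with $\mathcal H(z,p)\le\Delta$, define its *head* as the restriction of $z-p$ to
$$D\ \cup\ \{i\text{ not frozen}:\max(z_i,p_i)>\sigma\}\ \cup\ \{i:p_i>\Lambda^{58}\Delta\}.$$
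The rest of $z-p$ is its *tail*. End the window by adding to $\mathcal W$ the heads of all $u_j$ and $v_j$, and the head of $p_w$ if it is defined. Evaluate $G$ on each.

**Number of regressions.** The sketch, blocks and windows use $O(\Lambda^4T+BK\ell)=O(\sqrt n/\lambda)$ regressions.

To estimate scores, apply $A$ to $O(\log n)$ fresh Gaussian vectors supported on $D\cup\bar D$, and take inner products with the columns of the $a_k$. By the chi-square tail bound, all estimates in all rounds are accurate with probability $1-o(1)$.

Every minimizer has $\ell_1$ norm at most $Cn\log^2n$, so $|D|\le\sqrt n\Lambda^{14}/\lambda$. The scores sum to at most $8|D|\Lambda^8$. Accurate estimates therefore give frontiers of size at most $\sqrt n\Lambda^{103}$, and we abandon the attempt if one is larger. The size limits in the definition of a labeling and in Lemma 1(b) then hold. Choosing all labelings costs at most
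$$CB\Lambda^{186}\big(\Lambda^{372}n^{1/4}\Lambda^{52}+\log n\big)\le C\Lambda^{664}n^{1/4}\le\sqrt n/\lambda .$$

### 3.4 Convergence to the correct solution

**Lemma 3.** *If the conclusion of Lemma 2 holds and all score estimates are accurate, the algorithm stops.*

Suppose it does not. We find a stage in which most windows must produce a new direction, and then show that there is no room for so many.

*Step 1: the minimizers move little.* The Bregman divergence of $\psi$ dominates $\mathcal H$, because $a\log(a/b)-a+b\ge(\sqrt a-\sqrt b)^2$. The sets $\mathcal K$ shrink and $\psi$ increases. Optimality of $z_t$ therefore gives, for $t<t'$ and with the weights in force at time $t$,
$$\|\sqrt{z_{t'}}-\sqrt{z_t}\|^2\le\mathcal H(z_{t'},z_t)\le\Phi_{t'}-\Phi_t. \tag{9}$$
Split each interval $[t_0,t]$ into dyadic pieces, at most one of each length, as in the Rademacher–Menshov inequality. Cauchy–Schwarz and (9) yield
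$$\sum_i\max_{t_0\le t\le t_1}\big(\sqrt{z_{t,i}}-\sqrt{z_{t_0,i}}\big)^2\le C(\Phi_{t_1}-\Phi_{t_0})\log^2n. \tag{10}$$
In particular, $z_i^{\max}:=\max_tz_{t,i}$ satisfies $\sum_iz_i^{\max}\le Cn\log^4n$.

For $t<t'$, the equation added at time $t$ gives $\langle e_t,e_{t'}\rangle=\langle e_t,z_{t'}-z^\circ\rangle=0$. It also gives $\|e_t\|^2=\langle e_t,z_t-z_{t+1}\rangle$. Thus, when $e_t\ne0$,
$$\|e_t\|\le2\Big(\sum_iz_i^{\max}\frac{e_{t,i}^2}{\|e_t\|^2}\Big)^{1/2}(\Phi_{t+1}-\Phi_t)^{1/2}.$$
Orthogonality implies $\sum_te_{t,i}^2/\|e_t\|^2\le1$ for each $i$. Summing and using Cauchy–Schwarz gives $\sum_t\|e_t\|\le Cn\log^3n$.

Fix a stage in which the increase in $\Phi$, measured from the preceding minimizer, and the sum of the $\|e_t\|$ are both at most
$$Cn\log^3n/B=CK\Delta\log^3n/\lambda. \tag{11}$$
Call a window *calm* if both quantities are at most $\Delta$ from the start of the block producing $p_{w-1}$ to the end of the block producing $p_w$. All but $o(K)$ windows of this stage are calm.

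In a calm window,
$$\mathcal H(p_w,p_{w-1})\le\Delta,\qquad\|A(p_w-p_{w-1})\|\le C\Delta/\Lambda. \tag{12}$$
The first bound follows from (9) and joint convexity of $\mathcal H$. For the second, at least half of the residuals in each block have norm at most $2\Delta/\ell$. They are orthogonal, so their average has norm at most $3\Delta/\ell^{3/2}$.

*Step 2: tails are small and heads share a small support.* On the unfrozen part of a tail, $(\sqrt{z_i}+\sqrt{p_i})^2\le4\sigma$. On its frozen part, this quantity is at most $9\Lambda^{58}\Delta$, and $c_i\ge\Lambda^{132}$. Every tail $\tau$ therefore has
$$|\tau|^2\le4\sigma\Delta/\Lambda+9\Lambda^{59+58-132}\Delta^2=13\Delta^2/\Lambda^{15}.$$
Since $\tau_D=0$, this and (4) give
$$\|\tau\|\le4\Delta/\Lambda^7,\qquad\|\tau\|_Q\le\rho/\Lambda^4. \tag{13}$$

Let $S_\infty=\{i:z_i^{\max}>\Lambda^{58}\Delta\}$. Step 1 gives $|S_\infty|\le K/\Lambda^4$.

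Call an index *ordinary* if it is neither frozen nor in $D$. Ordinary coordinates are at most $\sigma/4$ in the minimizer preceding the stage. By (10) and (11), for any $\theta\ge\sigma/2$, at most $CK\Delta\log^5n/(\lambda\theta)$ of them exceed $\theta$ in some minimizer of the stage. For $\theta=\Delta$, these indices form a set $S_\Delta$ of size $o(K)$. For $\theta=\sigma/2$, there are at most $K\Lambda^{14}$.

Any other ordinary index in a head has $p_i\le\sigma/2$ and $z_i>\sigma$. There are at most $C\Delta/\sigma$ of these per head. The set $S$ of all ordinary indices appearing in heads during the stage thus has size at most $CK\ell\Lambda^{14}\le m$. It avoids the frontier, so Lemma 2 applies to it.

All heads lie in $\mathcal Z=\mathbb R^{D\cup S\cup S_\infty}$. The subspace $\mathcal V$ from Lemma 2 has codimension $q\le C\lambda^2K/\Lambda^4$ in $\mathcal Z$.

*Step 3: most windows cut off all of $\mathcal X$.* Let $\mathcal E_w$ be the image under $\Pi$ of the span of the heads in window $w$. It lies in the enlarged $\mathcal W$ and is $Q$-orthogonal to the old one. The spaces $\mathcal E_w\subseteq\mathcal Z$ are therefore mutually $Q$-orthogonal.

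Call the window *rough* if $\langle f',(G-\tilde G)f\rangle>\lambda$ for some $Q$-unit vectors $f,f'\in\mathcal E_w$. Equip $\mathcal Z$ with the $Q$ inner product. By (4) and (6), this bilinear form is the sum of a form of norm at most $C$ and a form of rank at most $2q$ and norm at most $10\Lambda^3$. Sum over rough windows, bounding the second form by its nuclear norm. This gives
$$(\lambda-C)\cdot\#\{\text{rough windows}\}\le20q\Lambda^3 .$$
Only $o(K)$ windows are rough.

Consider a window that is not rough. Add (7), evaluated at $u_j$, to the optimality condition for $u_j$. For every $z\in\mathcal X$ we obtain
$$\begin{aligned}\langle F(v_j),v_j-z\rangle\le{}&\tfrac\lambda2\big(\|z-u_{j-1}\|_\Pi^2-\|z-u_j\|_\Pi^2\big)\\&-\tfrac\lambda2\big(\|v_j-u_{j-1}\|_\Pi^2+\|v_j-u_j\|_\Pi^2\big)\\&+\langle v_j-u_j,\ G_1(v_j-u_{j-1})\rangle .\end{aligned}$$
Split the vectors in the last line into heads and tails. By (4) and (13), that line is at most
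$$\lambda\|v_j-u_j\|_\Pi\|v_j-u_{j-1}\|_\Pi+C\rho^2/\Lambda .$$
The middle line absorbs the product. Since $\lambda\rho^2/\ell\le\lambda^6\ell n/\Lambda=n/\lambda^2$, averaging over $j$ gives
$$\frac1\ell\sum_j\langle F(v_j),v_j-z\rangle\le\frac{\lambda\rho^2}{2\ell}+\frac{C\rho^2}\Lambda<\frac n{\lambda^2}.$$
Every point of $\mathcal X$ thus violates one of the cuts (8). The point $p_w$ satisfies them all, so $p_w\notin\mathcal X$.

*Step 4: a volume contradiction.* There are $K'\ge K/2$ windows that are calm and not rough. In each, (12) and Step 3 force $\|p_w-p_{w-1}\|_\Pi>\rho$. By (13), the head $h_w$ of $p_w$ is at $Q$-distance at least $\rho/2$ from the span of the heads of earlier windows. The $Q$-Gram matrix $\Omega$ of these $K'$ heads therefore satisfies
$$\det\Omega\ge(\rho^2/4)^{K'}. \tag{14}$$

Let $\delta^-$ denote $\delta$ with its entries in $S_\Delta\cup S_\infty$ set to zero, and put $Q_0(\delta)=|\delta^-|^2+\Lambda\|A\delta\|^2$. By (12) and (13),
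$$Q_0(h_w)\le\frac{4\Delta^2}\Lambda+\frac{4\Lambda^{58}\Delta^2}{\Lambda^{59}}+\frac{C\Delta^2}\Lambda\le\frac{C\rho^2}\lambda .$$
By (5), $\|\delta\|_Q^2\le CQ_0(\delta)$ for all $\delta\in\mathcal V$ that vanish on $S_\Delta\cup S_\infty$. These vectors form a subspace of codimension $q'=o(K)$ in $\mathcal Z$.

Pull this subspace back to the space of coefficients on the $h_w$. Eigenvalue interlacing shows that the $K'-q'$ smallest eigenvalues of $\Omega$ sum to at most $CK'\rho^2/\lambda$. The others are at most $n^C\rho^2$, since all points lie in $\mathcal B$. The arithmetic–geometric mean inequality gives
$$\det\Omega\le\rho^{2K'}(C/\lambda)^{K'-q'}n^{Cq'}.$$
Because $\lambda\ge n^{0.00001}$ and $q'=o(K')$, this contradicts (14). ∎

We can now prove Proposition 2. First, $z^*$ is unlikely to violate the bound on $\psi$. Its $i$th unweighted term is at most $1+z_i^*\log5n$, so initially $\psi(z^*)\le Cn\log n$.

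The frontiers within a stage are disjoint, and the adopted one is chosen uniformly. Over all stages, frontiers therefore add at most $B\Lambda^{132-186}Cn\log n=Cn\log n$ in expectation. By Lemma 1(b), dead indices add at most
$$B\Lambda^{132}\big(\sqrt n\Lambda^{290}+C\Lambda^{186-372}n\log n\big)\le Cn\log n .$$
By Markov's inequality, $\psi(z^*)\le n\log^2n$ throughout, with probability $1-o(1)$.

On this event and those of Lemma 3, the algorithm stops. Let $\mathcal K^\circ$ be the set of $z\in\mathcal B$ that satisfy all the added equations and $\psi(z)\le n\log^2n$. This set is known, compact and convex, and it contains $z^*$. Each of its points violates some cut.

By the minimax theorem, there are probability weights $\alpha_j$ on the cuts, computable without regressions, such that
$$\sum_j\alpha_j\langle F_j(v_j),v_j-z\rangle\le n/\lambda^2\qquad\text{for all }z\in\mathcal K^\circ .$$
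Here $F_j$ is the operator used for cut $j$. Setting $z=z^*$ and using (2) and convexity gives $\mathcal D(\sum_j\alpha_jv_j)\le n/\lambda^2$. Lemma 1(a) then finishes with $O(\sqrt n/\lambda)$ regressions.

Restart any attempt that fails or exceeds this budget. Whenever Lemma 1(a) finishes, its output is feasible and centered. The answer is therefore always correct, and the expected number of regressions is $O(\sqrt n/\lambda)=O(n^{0.49999})$. ∎

## 4 Numerical example

Proposition 4 of CGZ states that one run of the iterative rectifier finds all separated observations. The following Poisson data show that it can miss one.

| $y$ | regressor 1 | regressor 2 | regressor 3 | regressor 4 | regressor 5 |
|---|---|---|---|---|---|
| 0 | 1 | 0 | 0 | 0 | 0 |
| 0 | 0 | 1 | 0 | 0 | 0 |
| 0 | 0 | 0 | 1 | 0 | 0 |
| 0 | 0 | 0 | 0 | 1 | 0 |
| 0 | 2 | 1 | 1 | 1 | 0 |
| 1 | 0 | 0 | 0 | 0 | 1 |

The first four regressors sum to $(1,1,1,1,5,0)$, so all five zeros are separated. Here $L^\perp$ is spanned by $v=(2,1,1,1,-1)$.

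The rectifier begins by regressing $(-1,-1,-1,-1,-1,0)$ on the design. Whatever weight the last observation receives, the fitted values are $(0,-\frac12,-\frac12,-\frac12,-\frac32,0)$. They are nonpositive, so they form a fixed point, and the first observation is reported as not separated. A second run on the remaining sample would find it.

In the method of Proposition 1, $\kappa=3$. Every positive $s=\mathbf 1+tv$ has entries below $3$. After four doublings, $x_i>0.9\cdot16/3>3$ for all five zeros, and all are detected.

## 5 Concluding remarks

For every design, separation can be detected with $O(n^{1/2-c}\log2\bar\kappa)$ weighted regressions in expectation, where $c=10^{-5}$. The same exponent holds for following the central path of a linear program. Consequently, no $\sqrt n$ lower bound can hold for randomized methods on the sole ground that they see the constraints through weighted least squares.

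The algorithm is not a practical replacement for existing checks. Its advantage appears only at astronomical sample sizes, and I have not analyzed rounding error or the time spent between regressions. The bound of Lee and Sidford also remains better when the rank is much smaller than $n^{1-2c}$. The best exponent is unknown, as is whether an exponent below $1/2$ can be attained with nearly linear work per regression.

## Appendix: Additional proofs

**Proof of Lemma 1.** We use infeasible full Newton steps (Roos, 2006) and target following (Jansen et al., 1996).

Given $z>0$, a target $w>0$ and $\alpha\in[0,1]$, let $\delta=(\delta_x,\delta_s)$ solve
$$\delta\in\alpha(z^\circ-z)+\mathcal L,\qquad s\delta_x+x\delta_s=w-xs .$$
The solution is affine in $\alpha$, and two regressions with weights $s/x$ determine it for all $\alpha$. Put
$$a=\delta_x\sqrt{s/x},\qquad b=\delta_s\sqrt{x/s},\qquad r=a+b=\frac{w-xs}{\sqrt{xs}},\qquad g=a-b,$$
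and let $\chi(\delta)=-\delta_x^\top\delta_s$. The new products are $w+ab$, and
$$\|ab\|\le\tfrac14(\|g\|^2+\|r\|^2),\qquad\chi(\delta)=\tfrac14(\|g\|^2-\|r\|^2). \tag{15}$$
Since $\chi$ vanishes on $\mathcal L$, we have $\|g\|=\|r\|$ at $\alpha=0$. In every step below, $|a_i|,|b_i|\le0.36<\sqrt{x_is_i}$, so positivity is preserved.

(a) Write $p=(p_x,p_s)$. Start from $x=\sqrt{p_x/p_s}$ and $s=1/x$, with target $w=\mathbf 1$. Convexity of $\cosh$ gives $\chi(z^*-z)\le\mathcal D(p)/2$. At any $1$-centered point, $\|r\|\le0.11$ and
$$\chi(z^*-z)=\sum_i(x_is_i^*+s_ix_i^*-x_is_i-1)\ge-\|\sqrt{xs}-\mathbf 1\|^2\ge-\tfrac1{300}.$$

If $\|g\|\le1/4$ at $\alpha=1/2$, take $\alpha=1$. Then $\|g\|\le0.61$, so by (15) the new point is feasible and $1$-centered, and we are done.

Otherwise, take $\alpha\in(0,1/2)$ with $\|g\|=1/4$. The new point is $1$-centered, and $\chi(\delta)\ge1/80$. Expanding the identity $\chi(\delta-\alpha(z^*-z))=0$ gives
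$$\chi(z^*-z-\delta)=(1-\alpha)\big(\chi(z^*-z)-\chi(\delta)/\alpha\big).$$
The nonnegative quantity $f=\chi(z^*-z)+1/300$ therefore falls by at least
$$\alpha f+\frac1{200\alpha}\ge\max\Big\{\frac1{100},\frac{\sqrt f}8\Big\}.$$
This can happen only $O(1+\sqrt{\mathcal D(p)})$ times.

(b) Temporarily rescale so that $\mu^\circ=1$. Start at $z^\circ$ with $w=\mathbf 1$, and take $\alpha=0$. Raise $\sqrt w$ from $1$ to $W$ on the given pairs, in steps of Euclidean length at most $1/10$, making one Newton step after each.

If $\|xs-w\|\le1/10$ before a change, then $\|\sqrt w-\sqrt{xs}\|\le0.152$ after it, so $\|r\|\le1/3$. By (15), the Newton step restores $\|xs-w\|\le1/10$.

After $O(1+W\sqrt k)$ steps, undo the rescaling. We have a feasible $z>0$ with $x^\top s\le Cn$ and $x_is_i\ge W^2/4$ on the given pairs. In each pair, select the index with the smaller entry of $z$, breaking ties arbitrarily. Its partner's entry is at least $W/2$, so (1) gives the claim. ∎

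**Proof of Lemma 2.** The proof has three parts.

*Accuracy of the sketch.* Fix a labeling and $k$, and condition on the earlier matrices $\Gamma_{k'}$. Then $R=[I,\ a_k]$ is fixed and $\|R\|\le3\Lambda^2$. Put $\epsilon=\lambda\Lambda^4/\sqrt T$. By chi-square tail bounds and polarization, with probability at least $1/2$,
$$\|Y^\top Y-R^\top AR\|_{\max}\le\epsilon .$$

Gaussian isoperimetry (Borell, 1975) implies that a standard Gaussian vector is within distance $t$ of any given closed set of probability at least $1/2$, except with probability $e^{-t^2/2}$. There are at most $(4n+1)^{\sqrt n\Lambda^{290}}$ labelings. Take $t^2=C\sqrt n\Lambda^{290}\log n$ and apply a union bound. Since $T\ge\sqrt n/\Lambda^5$, with probability $1-o(1)$ every labeling and every $k$ admit a decomposition $Y=Y_0+Z_0$ with
$$\|Z_0\|_F\le3\Lambda^2t/\sqrt T\le\Lambda^{150},\qquad\|Y_0^\top Y_0-R^\top AR\|_{\max}\le\epsilon .$$
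Thus $(A,Z_0,Z_0^\top Z_0)$ satisfies (3). The rest of the proof is deterministic on this event.

Let $\mathcal I$ consist of the columns $S\cup\bar S$ in the first half of $R$ and the columns $S$ in its second half. Then $|\mathcal I|\epsilon\le3m\epsilon=3\lambda\sqrt K/\Lambda^6$. The corresponding columns of $Y$ satisfy
$$\|Y_{\mathcal I}\|\le\Lambda^{150}+3\Lambda^2+\sqrt{|\mathcal I|\epsilon}\le2\Lambda^{150}+K^{1/4}.$$
Subtract the two solutions of (3). Because $K\ge\Lambda^{1900}$, the $\mathcal I\times\mathcal I$ block of $R^\top(A_k-A)R$ has Frobenius norm at most
$$2|\mathcal I|\epsilon+4\Lambda^{150}\|Y_{\mathcal I}\|+2\Lambda^{300}\le C\lambda\sqrt K/\Lambda^6 .$$
For each $k$, the columns of this block from the second half therefore have at most $C\lambda^2K/\Lambda^8$ singular values above $\Lambda^{-2}$.

Next, stack the matrices $P_{D\cup\bar D}Aa_k$ for $k<\Lambda^4$, and restrict to the columns $S$. Columns in $H$ vanish, so the squared Frobenius norm is at most $2m\Lambda^{-81}$. At most $2K/\Lambda^4$ singular values exceed $\Lambda^{-31}$.

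Let $\mathcal V$ consist of those $\delta\in\mathbb R^{D\cup S}$ for which $b=\delta_S$ is orthogonal to all the corresponding right singular vectors. Its codimension is at most $C\lambda^2K/\Lambda^4$. For $\delta\in\mathcal V$, every $k$ including $*$, and every $f\in\mathbb R^{S\cup\bar S}$, the vector $g_k=a_k\delta$ satisfies
$$\begin{gathered}|\langle f,(A_k-A)g_k\rangle|\le\Lambda^{-2}\|f\|\|b\|,\qquad|\langle g_k,(A_k-A)g_k\rangle|\le\Lambda^{-2}\|b\|^2,\\ \|(Ag_k)_{D\cup\bar D}\|\le\Lambda^{-31}\|b\|.\end{gathered} \tag{16}$$
Recall also that $\|b\|^2\le\Lambda|\delta|^2$ and $\|\delta_D\|^2\le\Lambda^{59}|\delta|^2$.

*Proof of (5).* Put $\Theta=|\delta|^2+\Lambda\|A\delta\|^2$. Since $b=\delta-\delta_D$, (16) gives
$$\begin{aligned}\langle A_kg_k,g_k-b\rangle&\ge\|Ag_k\|^2-\langle Ag_k,A\delta\rangle+\langle Ag_k,\delta_D\rangle-2\Lambda^{-2}\|b\|^2\\&\ge\tfrac12\|Ag_k\|^2-3\Theta/\Lambda .\end{aligned}$$
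The vector $g_k-b$ is supported on $H$. Expanding the recursion $g_{k+1}=g_k-\Lambda^{-2}P_HA_kg_k$ therefore yields
$$\|g_{k+1}-b\|^2+\Lambda^{-2}\|Ag_k\|^2\le(1+2\Lambda^{-4})\|g_k-b\|^2+8\Theta/\Lambda^3 .$$
Initially $\|g_0-b\|^2\le\Lambda\Theta$. Iterating for $\Lambda^4$ steps gives $\|g_k\|^2\le C\Lambda\Theta$, and summing gives $\sum_k\|Ag_k\|^2\le C\Lambda^3\Theta$. By convexity,
$$\|g_*\|^2\le C\Lambda\Theta,\qquad\|Ag_*\|^2\le C\Theta/\Lambda .$$
The second bound in (16), with $k=*$, now proves (5).

*Proof of (6).* Let $u=(I-A)g_*\in\mathcal L$, and put
$$\xi=\delta-u=\delta_{D\cup H}-(g_*)_H+Ag_* .$$
Each of the first two terms has $d$-norm at most $\|\delta\|_Q$. For the third, $d_i\le\Lambda$ outside $\bar D$, so (16) gives
$$\|Ag_*\|_d^2\le\Lambda\big(\langle g_*,A_*g_*\rangle+\Lambda^{-2}\|b\|^2\big)+\Lambda^{59-62}\|b\|^2\le C\|\delta\|_Q^2 .$$
Hence $\|\xi\|_d\le C\|\delta\|_Q$.

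Define $u'$ and $\xi'$ from $\delta'$ in the same way. Since $G$ is skew-symmetric, $Gu=Ju$ and $\langle u,Ju'\rangle=0$,
$$\langle\delta',G\delta\rangle=\langle J\delta',u\rangle-\langle J\delta,u'\rangle+\langle\xi',G\xi\rangle .$$
The last term is at most $C\|\delta'\|_Q\|\delta\|_Q$ in absolute value.

Because $g_*$ vanishes on $\bar D$, the first term differs from the corresponding term of $\langle\delta',\tilde G\delta\rangle$ by
$$\langle Jb',(A_*-A)g_*\rangle-\langle J\delta'_D,Ag_*\rangle .$$
By (16), this is at most $2|\delta'||\delta|/\Lambda$ in absolute value. The second term is treated symmetrically, which proves (6). ∎
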